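# The optimal rate in Voiculescu's theorem, without regularity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A,B$ be arbitrary Hermitian $N\times N$ matrices and let $U$ be Haar unitary or Haar orthogonal. We prove that the eigenvalue counting function of $A+UBU^*$ is within $O(\log N)$ of the prediction of the free additive convolution, uniformly on the real line and with an absolute constant. The same holds for every self-adjoint polynomial in independent Haar matrices and arbitrary deterministic matrices. The constant then depends only on the number of Haar factors, and the order $\log N$ is optimal. Consequences include an averaged local law at all energies, the same rate for all polynomials in GUE or GOE matrices, and a local single ring theorem with a general deformation.

## 1. Introduction

### 1.1 Results

Let $U_1,\dots,U_r$ be independent, each Haar distributed on $U(N)$ or on $O(N)$. A *polynomial* $P$ is a finite sum of monomials $A_0V_1A_1\cdots V_kA_k$ with $k\ge0$. Here the $A_i\in M_N=M_N(\mathbb C)$ are deterministic, and each letter $V_i$ is some $U_j$ or $U_j^*$. The *length* of $P$ is the total number of letters. For example, $A+UBU^*$ has length 2.

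Let $u_1,\dots,u_r$ be free Haar unitaries that are free from $(M_N,\frac1N\mathrm{Tr})$. For self-adjoint $P$, let $\mu_{P(U)}$ be the empirical eigenvalue distribution of $P(U)$, and let $\mu_{P(u)}$ be the spectral distribution of $P(u)$. For $A+UBU^*$ the latter is $\mu_A\boxplus\mu_B$. For $A^{1/2}UBU^*A^{1/2}$ with $A\geq 0$ it is $\mu_A\boxtimes\mu_B$. Write
$$d_K(\mu,\nu)=\sup_{y\in\mathbb R}\big|\mu(-\infty,y]-\nu(-\infty,y]\big|.$$

**Theorem 1.** *For every $m$ there is a constant $C_m$ such that, for all $N\ge2$, all self-adjoint polynomials $P$ of length at most $m$, and all $t\ge0$,*
$$\mathbb P\Big(d_K(\mu_{P(U)},\mu_{P(u)})>C_m\frac{\log N+t}{N}\Big)\le e^{-t}.$$
*The order is optimal: for $P=U+U^*$ with $U$ Haar unitary, $\mathbb E\,d_K\ge c\,N^{-1}\log N$.*

There is no assumption on the coefficients, not even a norm bound. The measure $\mu_{P(u)}$ may have atoms, hard edges, cusps, or a number of gaps that grows with $N$.

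Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $P(U)$. Put $\gamma_j=\inf\{y:\mu_{P(u)}(-\infty,y]\ge j/N\}$, so that $\gamma_j=-\infty$ for $j\le0$ and $\gamma_j=+\infty$ for $j>N$.

**Corollary 2 (local law and rigidity).** *Let $k=\lceil C_m(\log N+t)\rceil$. With probability at least $1-e^{-t}$, simultaneously for all $z$ with $\operatorname{Im}z>0$ and all $j$,*
$$\Big|\frac1N\mathrm{Tr}\,(P(U)-z)^{-1}-\int\frac{d\mu_{P(u)}(y)}{y-z}\Big|\le\frac{\pi k}{N\operatorname{Im}z},\qquad\gamma_{j-k}\le\lambda_j\le\gamma_{j+k}.$$

**Corollary 3 (invariant ensembles).** *Let $H_1,\dots,H_r$ be independent. Assume each is Hermitian and unitarily invariant, or real symmetric and orthogonally invariant. Let $h_1,\dots,h_r$ be bounded self-adjoint variables with laws $\nu_j$, free from each other and from $M_N$. Let $P$ be a self-adjoint polynomial of length $m$ in self-adjoint letters, with coefficients in $M_N$. With probability at least $1-e^{-t}$,*
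$$d_K(\mu_{P(H)},\mu_{P(h)})\le C_{2m}\frac{\log N+t}N+2m\max_jd_K(\mu_{H_j},\nu_j).$$

For GUE and GOE matrices, with $\nu_j$ the semicircle law, the last term is $O(N^{-1}\log N)$ in probability by the rigidity theorem of [BMP]. Hence this rate holds for every self-adjoint polynomial in GUE, GOE and deterministic matrices.

**Corollary 4 (deformed single ring).** *Let $U,V$ be independent Haar unitaries, and let $A,\Sigma\in M_N$ satisfy $\|A\|,\|\Sigma\|,\|\Sigma^{-1}\|\le N^p$. Let $z_1,\dots,z_N$ be the eigenvalues of $A+U\Sigma V$, and let $\beta$ be the Brown measure of $A+u_1\Sigma u_2$. For every $f\in C_c^2(\mathbb C)$,*
$$\mathbb E\,\Big|\sum_if(z_i)-N\int f\,d\beta\Big|\le C_p(\log N)^2\,\|\Delta f\|_{L^1}.$$

The right side is unchanged when $f$ is translated or dilated, so this is a local law at every point and on every scale.

Theorem 1 counts eigenvalues. It does not exclude $O(\log N)$ outliers, and it makes no claim about eigenvectors.

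### 1.2 Previous results

Voiculescu [V] proved the qualitative statement behind Theorem 1.

For $A+UBU^*$, Chatterjee [Ch] and Kargin [K] obtained concentration estimates, and Kargin proved the first local law. The best rate is due to Bao, Erdős and Schnelli. They proved the local law and the rate $N^{-1+\epsilon}$ in the regular bulk [BES1, BES2]. In [BES3] they proved $d_K\le N^{-1+\epsilon}$ with high probability on the whole line, together with edge rigidity. That result assumes, among other things, that $\mu_A$ and $\mu_B$ are within $N^{-1+\epsilon}$ of fixed densities, each supported on one interval with power-law edges of exponent in $(-1,1)$. Their paper [BES4] shows that the free convolution of such densities has the shape required in [BES3]. Ding and Ji [DJ] treated products under similar assumptions. Supports and singularities of more general free convolutions were studied in [MS, Mo, BBH].

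General polynomials in Haar and deterministic matrices are named in [BES3] as the larger family of interest. For these, Parraud [P] proved quantitative estimates for smooth test functions. For polynomials in Wigner matrices, Erdős, Krüger and Nemish [EKN] proved a bulk local law under a stability condition. Guionnet, Huang and Wang [GHW] recently verified that condition outside a finite set of energies, on the way to bulk universality. For Kolmogorov distance on the whole line, Banna and Mai [BM] obtained a small negative power of $N$ for GUE polynomials.

Optimal-scale single ring theorems were proved in [BES5] for $A=0$ inside the ring, and in [HZ] for deformations under further hypotheses.

To my knowledge, Theorem 1 is the first bound of order $N^{-1+o(1)}$ for arbitrary $A$ and $B$, and the first for general polynomials. In the setting of [BES3] it replaces $N^\epsilon$ by $\log N$ in the rate.

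### 1.3 Method

The usual proof of a local law inverts the linearised subordination equations, and regularity assumptions enter there. We proceed differently. We reveal the Haar matrices one column at a time and keep the unrevealed part free. This gives a process that starts at the free prediction and ends at the true eigenvalue count.

A Möbius change of coordinates, chosen by Brouwer's theorem, lets us damp the problem while changing the count by only $O(1)$. In those coordinates, stability follows from a rank inequality and Cauchy's estimate. As a result, revealing a fixed fraction of the remaining columns changes the count by $O(1)$ with probability at least $1/2$. Only $O(\log N)$ such rounds are needed.

Several ingredients come from earlier work:

- Inequality (3.1) is a matrix form of the inequality $\widehat I_\alpha\widehat I_\beta\le1$ of [BES4].
- The fixed-point approach to subordination comes from [BB, HRS, BMS], and linearisation from [HT, A].
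- Column-by-column factorisation of a Haar determinant appears in [BHNY].
- Interpolation between random and free models appears in [CGP, BBvH].
- Lemma 10 is a version of Pleijel's inequality [Pl].

## 2. A determinant theorem

Fix $d\ge1$ and a colouring $\kappa:\{1,\dots,d\}\to\{1,\dots,q\}$. Let
$$\mathcal B=\{b\in M_d:\ b_{ij}=0\text{ whenever }\kappa(i)\ne\kappa(j)\}.$$
We identify $M_d$ with $M_d\otimes1\subset M_d(M_n)$. Define a conditional expectation $\mathsf E:M_d(M_n)\to\mathcal B$ by
$$(\mathsf EY)_{ij}=\mathbf 1_{\kappa(i)=\kappa(j)}\,\tfrac1n\mathrm{Tr}\,Y_{ij}.$$
Probabilistic expectation is denoted by $\mathbb E$.

Let $W_1,\dots,W_q$ be independent, each Haar on $U(n)$ or $O(n)$. We call $W=\mathrm{diag}(W_{\kappa(1)},\dots,W_{\kappa(d)})$ a *coloured Haar matrix of size $n$*. Define $w$ in the same way from free Haar unitaries $w_1,\dots,w_q$ that are free from $M_n$. Both $W$ and $w$ commute with $\mathcal B$.

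We write $\mathrm{Tr}_d$ for the trace of $M_d$. The symbol $\mathrm{Tr}$ denotes the unnormalised trace on larger matrix algebras and its extension to the free model, where $\mathrm{Tr}\,1=dn$. A *strict contraction* is an operator of norm less than 1. For strict contractions $X\in M_d(M_n)$ and $Z\in M_d$, put
$$\Lambda(X,Z)=\mathrm{Tr}\log(1-Zw^*Xw).$$
All logarithms are principal. In Sections 2–5, constants $c,C$ and implied constants depend only on $d$.

**Theorem 5.** *For all $n\ge1$ and all strict contractions $X,Z$,*
$$\mathbb E\exp\Big(c\,\big|\operatorname{Im}\mathrm{Tr}\log(1-ZW^*XW)-\operatorname{Im}\Lambda(X,Z)\big|\Big)\le2n.$$

We use two standard tools.

**(A) Logarithms.** Along a smooth path of operators with spectrum off $(-\infty,0]$, we have $(\mathrm{Tr}\log a)'=\mathrm{Tr}(a^{-1}a')$. This expression is additive over products. So if a factorisation holds along a path, the corresponding identity for $\mathrm{Tr}\log$ holds on the whole path as soon as it holds at one point. Unless another path is specified, we scale a contraction to $0$.

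**(B) Cauchy and Schwarz estimates.** Let $f$ be holomorphic on a ball of radius $a$ about $y_0$ in a normed space. If $\|f\|\le1$, then $\|f(y)-f(y_0)\|\le2\|y-y_0\|/a$. If $f$ is scalar and $|\operatorname{Im}f|\le A$, then $\|\partial f(y_0)\|\le2A/a$. We also use the interior bounds for a harmonic function and its gradient in terms of its $L^2$ norm.

## 3. Subordination

**Lemma 6.** *Let $\mathsf E$ be a conditional expectation from a unital $C^*$-algebra onto its unital subalgebra $\mathcal B$. Let $Y$ and $b\in\mathcal B$ be strict contractions. There is a unique $e=e_Y(b)\in\mathcal B$ such that*
$$S=(1-Yb)^{-1}(Y-e)$$
*satisfies $\mathsf ES=0$. It is holomorphic in $(Y,b)$, it satisfies $\|e\|\le\|Y\|$, and*
$$\mathsf E[S^*(1-b^*b)S]\le1-e^*e,\tag{3.1}$$
$$Y(1-bY)^{-1}=e(1-be)^{-1}+S(1-be)^{-1}.\tag{3.2}$$

*Proof.* Since $\operatorname{Re}(1-Yb)^{-1}\ge\frac12$, the element $\mathsf E[(1-Yb)^{-1}]$ is invertible. The unique solution is
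$$e=\big(\mathsf E[(1-Yb)^{-1}]\big)^{-1}\,\mathsf E[(1-Yb)^{-1}Y].$$
The definition of $S$ can be written as $e+S=Y(1+bS)$. Since $\mathsf ES=0$, this gives
$$e^*e+\mathsf E[S^*S]\le\|Y\|^2\big(1+\mathsf E[S^*b^*bS]\big).$$
Both $\|e\|\le\|Y\|$ and (3.1) follow. To check (3.2), multiply it by $1-Yb$ on the left and by $1-be$ on the right. ∎

The subordination equations for $(X,Z)$ are
$$\sigma=e_X(\omega),\qquad\omega=e_Z(\sigma).\tag{3.3}$$
The holomorphic map $e_Z\circ e_X$ sends the open unit ball of $\mathcal B$ into the closed ball of radius $\|Z\|<1$. By the Earle–Hamilton theorem [EH], such a map has a unique fixed point, and its iterates converge to that point.

The convergence is locally uniform by Vitali's theorem, so the derivative at the fixed point has spectral radius less than 1. By the implicit function theorem, the solution $\sigma(X,Z),\omega(X,Z)$ of (3.3) is holomorphic in $(X,Z)$. The same argument applies to any conditional expectation, and gives smooth dependence when the expectation depends smoothly on a parameter.

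For any strict contractions $\sigma,\omega\in\mathcal B$ and $Z\in M_d$, write
$$T=X(1-\omega X)^{-1},\qquad g=\sigma(1-\omega\sigma)^{-1},\qquad J_Z=(1-\omega\sigma)(1-Z\sigma)^{-1}.$$
For every $\zeta$,
$$1-(Z-\omega)(g+\zeta)=J_Z^{-1}\big(1-J_Z(Z-\omega)\zeta\big).\tag{3.4}$$
By Lemma 6,
$$\sigma=e_X(\omega)\ \Rightarrow\ \mathsf ET=g,\qquad\quad\omega=e_Z(\sigma)\ \Rightarrow\ \mathsf E[J_Z(Z-\omega)]=0.\tag{3.5}$$

**Lemma 7.** *The solution of (3.3) is a critical point of*
$$\Phi(\sigma,\omega)=\mathrm{Tr}\log(1-\omega X)+n\,\mathrm{Tr}_d\log(1-Z\sigma)-n\,\mathrm{Tr}_d\log(1-\omega\sigma),$$
*and the critical value is $\Lambda(X,Z)$. Consequently,*
$$\partial_Z\Lambda[B]=-n\,\mathrm{Tr}_d(MB),\qquad M=\sigma(1-Z\sigma)^{-1}.\tag{3.6}$$

*Proof.* The critical point equations are $\mathsf ET=g$ and $\mathsf E[Z(1-\sigma Z)^{-1}]=\omega(1-\sigma\omega)^{-1}$. Both follow from (3.2).

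By analyticity, it suffices to identify the critical value for small $Z$. Then $\omega$ is also small. Put $R=J_Z(Z-\omega)$. By (3.4),
$$1-Zw^*Xw=J_Z^{-1}\,\big(1-Rw^*(T-g)w\big)\,w^*(1-\omega X)w.$$
By (A), it remains to show that $\mathrm{Tr}\,(Rw^*(T-g)w)^k=0$ for all $k\ge1$.

By (3.5), $\mathsf ER=\mathsf E(T-g)=0$. The entries of the $k$-th power are therefore linear combinations of words
$$w_{a_1}^*t_1w_{b_1}\,w_{a_2}^*t_2w_{b_2}\cdots w_{a_k}^*t_kw_{b_k},\qquad t_l\in M_n,$$
where $b_l\ne a_{l+1}$, and where $t_l$ is traceless whenever $a_l=b_l$. Split each $t_l$ into its scalar and traceless parts. Every resulting term is an alternating product of traceless matrices and nontrivial reduced words in the $w_a$. Its trace vanishes by freeness. ∎

## 4. Revealing one column

### 4.1 Eliminating coordinates

Let $Y\in M_d(M_n)$ and $Z_1\in M_d$ be strict contractions. Write $Y$ in blocks according to $\mathbb C^n=\mathbb C^k\oplus\mathbb C^{n-k}$, and set
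$$\mathsf R_k(Y)=Y_{22}+Y_{21}(1-Z_1Y_{11})^{-1}Z_1Y_{12}\in M_d(M_{n-k}).$$
Equivalently, $\mathsf R_k(Y)v=v'$ exactly when $Y(Z_1y,v)=(y,v')$ for some $y$. This description shows that $\|\mathsf R_k(Y)\|\le\|Y\|$ and that $\mathsf R_{k+1}=\mathsf R_1\circ\mathsf R_k$.

Let $H$ be a contraction on the second summand, possibly with entries in a larger tracial algebra. The Schur complement formula and (A) give
$$\mathrm{Tr}\log\big(1-(Z_1\oplus H)Y\big)=\mathrm{Tr}\log(1-Z_1Y_{11})+\mathrm{Tr}\log\big(1-H\,\mathsf R_k(Y)\big).\tag{4.1}$$

Let $O$ be a coloured Haar matrix of size $n$, and let $x_a$ be the first column of $O_a$. Define the isometry $x:\mathbb C^d\to\mathbb C^d\otimes\mathbb C^n$ that sends the $i$-th basis vector to its tensor product with $x_{\kappa(i)}$. It satisfies $xb=bx$ for $b\in\mathcal B$. For deterministic $B\in M_d(M_n)$,
$$\mathbb E\,x^*Bx=\mathsf EB,\qquad\text{and}\qquad\mathbb E\|x^*Bx\|^2\le2n^{-2}\,\mathrm{Tr}\,B^*B\quad\text{if }\mathsf EB=0.\tag{4.2}$$
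This follows entry by entry from the second and fourth moments of a uniform vector on the real or complex sphere.

Put $X'=\mathsf R_1(O^*XO)$. For strict contractions $\omega\in\mathcal B$, define
$$h(\omega)=\mathrm{Tr}_d\log(1-Z_1x^*Xx)+\mathrm{Tr}\log(1-\omega X')-\mathrm{Tr}\log(1-\omega X).$$
By (4.1), with $Y=O^*XO$,
$$h(\omega)=\mathrm{Tr}\log(1-(Z_1\oplus\omega)Y)-\mathrm{Tr}\log(1-\omega Y).$$
In particular, $h(\omega)=0$ if $Z_1=\omega$. Moreover,
$$e^{h(\omega)}=\det\big(1-(Z_1-\omega)x^*Tx\big),\qquad|\operatorname{Im}h(\omega)|\le\pi d.\tag{4.3}$$
The first formula is the determinant identity for a perturbation of rank $d$. For the second, note that $1-(Z_1\oplus\omega)Y$ and $1-\omega Y$ have positive definite real parts and the same lower right block. Their Schur complements with respect to that block are $d\times d$ matrices with positive definite real parts. Each contributes at most $\pi d/2$ to $|\operatorname{Im}h|$.

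### 4.2 The one-step estimate

**Proposition 8.** *There is $K_0=K_0(d)\ge1$ with the following property. Suppose that $0<\varepsilon\le\frac12$, that $\varepsilon n\ge K_0$, and that*
$$\|Z_1\|,\|Z_2\|\le1-\tfrac\varepsilon2,\qquad\|Z_1-Z_2\|\le\varepsilon,\qquad\|\sigma(X,Z_2)\|\le\tfrac14.$$
*Then the random variable*
$$\delta=\operatorname{Im}\big[\mathrm{Tr}_d\log(1-Z_1x^*Xx)+\Lambda(X',Z_2)-\Lambda(X,Z_2)\big]$$
*satisfies $|\delta|\le2\pi d$, $\ |\mathbb E\delta|\le C\varepsilon$ and $\mathbb E\delta^2\le C\varepsilon$.*

*Proof.* Throughout, $Z_1$ is fixed and $Z$ is a variable. Put $\sigma_*=\sigma(X,Z_2)$ and $c_0=1/256$. Note that $1/n\le\varepsilon$.

**Step 1: interpolation and stability.** For $s\in[0,1]$, equip $M_d(M_n)\oplus M_d(M_{n-1})$ with the conditional expectation
$$\mathsf E_s(Y\oplus Y')=\frac{(1-s)n\,\mathsf EY+s(n-1)\,\mathsf EY'}{n-s}.$$
Let $\sigma_s(Z),\omega_s(Z)$ solve (3.3) for $X\oplus X'$ and $\mathsf E_s$. As in Lemma 7, this pair is a critical point of
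$$\Phi_s=\mathrm{Tr}\log(1-\omega X)+s\,h(\omega)+(n-s)\big[\mathrm{Tr}_d\log(1-Z\sigma)-\mathrm{Tr}_d\log(1-\omega\sigma)\big].$$
Let $\Lambda_s(Z)$ be the critical value. It is holomorphic for $\|Z\|<1$, and Lemma 7 gives $\delta=\operatorname{Im}(\Lambda_1-\Lambda_0)(Z_2)$. By criticality,
$$\partial_s\Lambda_s(Z)=\ell_s(Z):=h(\omega_s)-\mathrm{Tr}_d\log(1-Z\sigma_s)+\mathrm{Tr}_d\log(1-\omega_s\sigma_s),$$
$$\partial_Z\Lambda_s[B]=-(n-s)\,\mathrm{Tr}_d(M_sB),\qquad M_s=\sigma_s(1-Z\sigma_s)^{-1}.$$
By (4.3), $|\operatorname{Im}\ell_s|\le2\pi d$ everywhere. In particular, $|\delta|\le2\pi d$.

Let $\|Z-Z_2\|\le c_0\varepsilon$. Applying (B) on the ball of radius $\varepsilon/2$ about $Z_2$ gives $\|\sigma_0(Z)-\sigma_*\|\le1/64$. Hence $\|M_0\|\le1$.

Suppose that $|\operatorname{Im}(\Lambda_s-\Lambda_0)|\le A$ on the ball of radius $c_0\varepsilon$ about $Z$. Then (B) gives $\|(n-s)M_s-nM_0\|\le CA/\varepsilon$. Since
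$$\sigma_s-\sigma_0=(1-\sigma_sZ)(M_s-M_0)(1-Z\sigma_0),$$
we obtain the stability estimate
$$\|\sigma_s(Z)-\sigma_0(Z)\|\le C\,\frac{A+\varepsilon}{\varepsilon n}.\tag{4.4}$$
We may always take $A=2\pi d$. So, for $K_0$ large enough,
$$\|\sigma_s(Z)-\sigma_*\|\le\tfrac1{32}\qquad\text{for all }s\in[0,1]\text{ and }\|Z-Z_2\|\le c_0\varepsilon.\tag{4.5}$$

**Step 2: the fluctuation.** Consider the deterministic domain
$$\Omega=\{(\sigma,Z)\in\mathcal B\times M_d:\ \|\sigma-\sigma_*\|<\tfrac1{16},\ \|Z-Z_2\|<\tfrac\varepsilon{16}\}.$$
Let $\Omega'$ be the closed concentric domain with half these radii. For $(\sigma,Z)\in\Omega$, put
$$\omega=e_Z(\sigma),\qquad Q=(1-\omega^*\omega)^{1/2}\in\mathcal B.$$
Then $\|\sigma\|\le\frac12$, $\ \|\omega\|\le1-\varepsilon/4$ and $Q\ge\sqrt\varepsilon/2$.

Apply (3.1) with $Y=Z$ and $b=\sigma$. The matrix $S=(1-Z\sigma)^{-1}(Z-\omega)$ satisfies $\mathsf E[S^*S]\le\frac43Q^2$. Hence $\mathrm{Tr}_d(Q^{-1}S^*SQ^{-1})\le\frac43d$. Together with $\|Z_1-Z\|\le2\varepsilon$, this gives
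$$\|(Z_1-\omega)Q^{-1}\|\le C.\tag{4.6}$$

The function $e=e_X(e_Z(\sigma))$ is holomorphic and bounded by 1 on the concentric domain with eight times the radii of $\Omega$. It equals $\sigma_*$ at the centre. By (B), $\|e\|\le\frac12$ on $\Omega$.

Now apply (3.1) and (3.2) with $Y=X$ and $b=\omega$. They show that $B=Q(T-\mathsf ET)$ satisfies $\mathsf EB=0$ and $\mathsf E[B^*B]\le4$. Define
$$\xi(\sigma,Z)=(Z_1-\omega)(x^*Tx-\mathsf ET),\qquad\psi(\sigma,Z)=\mathrm{Tr}_d(J_{Z_1}\xi).$$
Both functions are holomorphic on $\Omega$, and $\|J_{Z_1}\|\le3$. Since $\xi=(Z_1-\omega)Q^{-1}x^*Bx$, estimates (4.2) and (4.6) give, at each point of $\Omega$,
$$\mathbb E\psi=0,\qquad\mathbb E\|\xi\|^2\le C/n.$$
Let $\rho^2$ be the average of $\|\xi\|^2$ over $\Omega$. Fubini's theorem and the interior estimates, with $Z$ rescaled by $\varepsilon$, yield
$$\mathbb E\rho^2\le C/n,\qquad\|\xi\|+|\psi|+\|\partial_\sigma\psi\|\le C\rho\quad\text{on }\Omega'.\tag{4.7}$$

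**Step 3: expansion of $\ell_s$.** Fix $s$ and $Z$ with $\|Z-Z_2\|\le c_0\varepsilon$. Write $\sigma=\sigma_s(Z)$ and $\omega=\omega_s(Z)=e_Z(\sigma)$. By (4.5), $(\sigma,Z)\in\Omega'$.

We first bound $\Gamma=\mathsf ET-g\in\mathcal B$. Criticality of $\Phi_s$ in $\omega$ says that
$$n\,\mathrm{Tr}_d(b\Gamma)=s\big(\partial h(\omega)[b]-\mathrm{Tr}_d(bg)\big),\qquad b\in\mathcal B.$$
Here $\|g\|\le1$. The element $\omega+b$ is a strict contraction if $\|b\|<\varepsilon/4$. The element $\omega+bQ$ is a strict contraction if $\|b\|<\sqrt\varepsilon/4$. Indeed, for a unit vector $v$ and $y=\|Qv\|\ge\sqrt\varepsilon/2$,
$$\|(\omega+bQ)v\|\le1-y^2/2+\|b\|y<1.$$
Apply (B) to $b\mapsto h(\omega+b)$ and to $b\mapsto h(\omega+bQ)$, using (4.3). This gives
$$\|\Gamma\|\le\frac C{\varepsilon n},\qquad\|Q\Gamma\|\le\frac C{n\sqrt\varepsilon}\le C\sqrt\varepsilon.\tag{4.8}$$
Set $\chi=(Z_1-\omega)(x^*Tx-g)=\xi+(Z_1-\omega)\Gamma$. By (4.6)–(4.8),
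$$\|\chi\|\le C(\rho+\sqrt\varepsilon).$$

Next let
$$\tilde\ell=h(\omega)-\mathrm{Tr}_d\log(1-Z_1\sigma)+\mathrm{Tr}_d\log(1-\omega\sigma).$$
Then $\tilde\ell=\ell_s(Z)+O(\varepsilon)$ and $|\operatorname{Im}\tilde\ell|\le2\pi d$. By (3.4) and (4.3), $e^{\tilde\ell}=\det(1-J_{Z_1}\chi)$.

If $\|\chi\|\le1/6$, then $\tilde\ell=\mathrm{Tr}_d\log(1-J_{Z_1}\chi)$. To check the branch, move $Z_1$ along the segment to $\omega$, keeping $\sigma,\omega,x$ fixed. Along the segment $\|J_{Z_1}\chi\|\le\frac12$, and both sides vanish at its end. Therefore
$$\operatorname{Im}\tilde\ell=-\operatorname{Im}\mathrm{Tr}_d(J_{Z_1}\chi)+O(\|\chi\|^2).$$
This estimate also holds when $\|\chi\|>1/6$, because $\operatorname{Im}\tilde\ell$ is bounded.

Since $\Gamma\in\mathcal B$,
$$\mathrm{Tr}_d(J_{Z_1}\chi)=\psi(\sigma,Z)+\mathrm{Tr}_d\big(\mathsf E[J_{Z_1}(Z_1-\omega)]\,\Gamma\big).$$
By (3.5), the conditional expectation in the last term vanishes when $Z_1$ is replaced by $Z$. It is therefore $O(\varepsilon)$, and the last term is $O(1/n)$ by (4.8). We have proved
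$$\operatorname{Im}\ell_s(Z)=-\operatorname{Im}\psi(\sigma_s(Z),Z)+O(\rho^2+\varepsilon).\tag{4.9}$$

**Step 4: conclusion.** Use (4.7) and (4.9) when $\rho\le1$, and the bound $2\pi d$ when $\rho>1$. In both cases,
$$|\operatorname{Im}\ell_s(Z)|\le C(\rho+\varepsilon)\qquad\text{for all }s\text{ and }\|Z-Z_2\|\le c_0\varepsilon.$$
Hence $|\delta|\le C(\rho+\varepsilon)$, which gives $\mathbb E\delta^2\le C\varepsilon$.

We can now apply (4.4) at $Z=Z_2$ with $A=C(\rho+\varepsilon)$. It gives $\|\sigma_s(Z_2)-\sigma_*\|\le C(\rho+\varepsilon)$. Insert this into (4.9), use the derivative bound in (4.7), and integrate over $s$:
$$\delta=-\operatorname{Im}\psi(\sigma_*,Z_2)+O(\rho^2+\varepsilon).$$
The point $(\sigma_*,Z_2)$ is deterministic, so the first term has mean zero. Thus $|\mathbb E\delta|\le C\varepsilon$. ∎

## 5. Proof of Theorem 5

Proposition 8 requires $\|Z\|$ to be separated from 1 and $\sigma$ to be small. The next two lemmas show that both can be arranged at bounded cost.

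### 5.1 Centring and damping

**Lemma 9.** *Let $X\in M_d(M_n)$ and $Z\in M_d$ be strict contractions, and let $0<\lambda<1$. There are strict contractions $\hat X\in M_d(M_n)$ and $\hat Z\in M_d$ such that $\sigma(\hat X,\lambda\hat Z)=0$ and*
$$\mathrm{Tr}\log(1-\hat Zv^*\hat Xv)-\mathrm{Tr}\log(1-Zv^*Xv)$$
*is the same number for all unitaries $v$ commuting with $\mathcal B$, in any tracial extension of $M_d(M_n)$.*

*Proof.* For a strict contraction $b\in\mathcal B$, let $D_b=(1-b^*b)^{1/2}$. The Möbius map
$$\varphi_b(Y)=D_{b^*}^{-1}(Y-b)(1-b^*Y)^{-1}D_b=D_{b^*}(1-Yb^*)^{-1}(Y-b)D_b^{-1}$$
is a bijection of the strict contractions, with inverse $\varphi_{-b}$. Multiplying out gives
$$1-\varphi_{b^*}(Z)\varphi_b(X)=D_b(1-Zb)^{-1}(1-ZX)(1-b^*X)^{-1}D_b.\tag{5.1}$$

We take $\hat X=\varphi_b(X)$ and $\hat Z=\varphi_{b^*}(Z)$. Since $\varphi_b(v^*Xv)=v^*\hat Xv$, the assertion about $v$ holds for every $b$. It follows from (5.1) and (A), by scaling $b$ to $0$.

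To choose $b$, put
$$a(b)=\varphi_{-b^*}\big(\lambda\,\mathsf E\varphi_{b^*}(Z)\big)\in\mathcal B.$$
The map $b\mapsto e_X(a(b))$ is continuous, and by Lemma 6 it sends the closed ball $\{\|b\|\le\|X\|\}$ into itself. Let $b$ be a fixed point, given by Brouwer's theorem.

Write $a=a(b)$ and $\hat a=\varphi_{b^*}(a)=\lambda\,\mathsf E\hat Z$. Then $\hat a=e_{\lambda\hat Z}(0)$. By (5.1) with $a$ in place of $Z$,
$$\hat X(1-\hat a\hat X)^{-1}=D_{b^*}^{-1}(1-ba)\big[X(1-aX)^{-1}-b(1-ab)^{-1}\big](1-ab)D_b^{-1}.$$
The bracket has zero conditional expectation by (3.2), because $b=e_X(a)$. Using (3.2) again, we get $e_{\hat X}(\hat a)=0$. So $(0,\hat a)$ solves (3.3) for $(\hat X,\lambda\hat Z)$. ∎

**Lemma 10.** *Let $Y$ be a strict contraction in a tracial $C^*$-algebra with $\mathrm{Tr}\,1=dn$, and let $f(\lambda)=\mathrm{Tr}\log(1-\lambda Y)$. Then $|\operatorname{Im}f(1)|\le\pi dn/2$. For $0<\varepsilon\le\frac12$,*
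$$|\operatorname{Im}f(1)-\operatorname{Im}f(1-\varepsilon)|\le7\varepsilon\big(dn+|f'(1-\varepsilon)|\big).$$

*Proof.* The function $dn-2\lambda f'(\lambda)=\mathrm{Tr}\,(1+\lambda Y)(1-\lambda Y)^{-1}$ is holomorphic with positive real part near the closed unit disc. By the Herglotz formula,
$$f(\lambda)=\int_{|\zeta|=1}\log(1-\lambda\zeta)\,d\nu(\zeta),$$
where $\nu$ is a positive measure of mass $dn$ with continuous density. This gives the first bound.

Let $\lambda=1-\varepsilon$, $\ y=|1-\zeta|$ and $q_s=|1-s\zeta|^2=(1-s)^2+sy^2$. Then $\partial_s\operatorname{Im}\log(1-s\zeta)=-\operatorname{Im}\zeta/q_s$. For $\lambda\le s\le1$,
$$|\operatorname{Im}\zeta|\le y,\qquad|q_s-q_\lambda|\le\varepsilon^2+\varepsilon y^2,\qquad\int_\lambda^1\frac y{q_s}\,ds\le\frac\pi{\sqrt2}.$$
Consequently,
$$\big|\operatorname{Im}[f(1)-f(\lambda)-\varepsilon f'(\lambda)]\big|\le\frac\pi{\sqrt2}\int\frac{\varepsilon^2+\varepsilon y^2}{q_\lambda}\,d\nu\le\frac{\pi\varepsilon}{\sqrt2}\Big(\int\frac{1-\lambda^2}{q_\lambda}\,d\nu+2dn\Big).$$
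The last integral equals $\operatorname{Re}(dn-2\lambda f'(\lambda))$, which is at most $dn+2|f'(\lambda)|$. ∎

### 5.2 The process

Let $O^{(1)},\dots,O^{(n)}$ be independent coloured Haar matrices of sizes $n,n-1,\dots,1$. For each colour we use the same type of group as in $W$. Put
$$G_k=O^{(1)}(1_1\oplus O^{(2)})\cdots(1_{k-1}\oplus O^{(k)}),\qquad G_0=1.$$
Then $G_n$ has the law of $W$, and we take $W=G_n$. Stopping times refer to the filtration generated by the $O^{(k)}$.

For strict contractions $Z_1,Z_2\in M_d$, define
$$X_k(Z_1)=\mathsf R_k(G_k^*XG_k),$$
$$L_k(Z_1,Z_2)=\mathrm{Tr}\log\big(1-Z_1(G_k^*XG_k)_{11}\big)+\Lambda(X_k(Z_1),Z_2).$$
The block $11$ refers to the first $k$ coordinates, and empty matrices contribute $0$. The function $L_k$ is holomorphic and has the following two properties.

**(i)** We have $X_{k+1}=\mathsf R_1(O^{(k+1)*}X_kO^{(k+1)})$. Apply (4.1) to the corner formed by the first $k+1$ coordinates. It shows that $\operatorname{Im}(L_{k+1}-L_k)(Z_1,Z_2)$ is the variable $\delta$ of Proposition 8 for the matrix $X_k(Z_1)$, in dimension $n-k$.

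**(ii)** We have
$$L_k(Z,Z)=\mathrm{Tr}\log(1-Zv_k^*Xv_k),\tag{5.2}$$
where $v_k$ is a unitary that commutes with $\mathcal B$ and does not depend on $X$ or $Z$. Moreover, $v_0=w$ and $v_n=W$.

To see (ii), write the tracial algebra generated by $M_{n-k}$ and its free Haar unitaries as $M_{n-k}(\mathcal N)$, using matrix units. Let $w'$ be the corresponding coloured free unitary. Take $v_k=G_k(1_k\oplus w')\in M_d(M_n(\mathcal N))$, and apply (4.1) with $H=w'Zw'^*$.

**Proposition 11.** *There are $\theta\in(0,\frac12]$, $K_1$ and $n_0$, depending only on $d$, with the following property. For $n\ge n_0$ and any strict contractions $X,Z$, there is a stopping time $1\le\tau\le\lfloor\theta n\rfloor$ such that*
$$|\operatorname{Im}(L_\tau-L_0)(Z,Z)|\le K_1\quad\text{surely},\qquad\mathbb P(\tau=\lfloor\theta n\rfloor)\ge\tfrac12.$$

*Proof.* Let $\varepsilon=K/n$, where $K\ge2K_0$ is chosen below. Once $K$ and $\theta$ are fixed, we take $n_0\ge\max(2K,2/\theta)$.

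By Lemma 9 and (5.2), replacing $(X,Z)$ by $(\hat X,\hat Z)$ does not change $(L_k-L_0)(Z,Z)$. We may therefore assume that
$$\sigma(X,Z_*)=0,\qquad Z_*=(1-\varepsilon)Z.$$
Put $o=(Z_*,Z_*)$. By (3.6), $\partial L_0(o)=0$.

Let $\mathcal O=\{(Z_1,Z_2):\|Z_i-Z_*\|<\varepsilon/16\text{ for }i=1,2\}$. Let $\|\cdot\|_2$ be the $L^2$ norm for normalised Lebesgue measure on $\mathcal O$. The function $f_k=\operatorname{Im}(L_k-L_0)$ is harmonic, so interior estimates give
$$|f_k(o)|+\varepsilon\|\partial L_k(o)\|\le C_1\|f_k\|_2,\qquad C_1=C_1(d).\tag{5.3}$$
Fix $K=\max(2K_0,32C_1)$, and define
$$\tau=\min\{k:\|f_k\|_2>1\}\wedge\lfloor\theta n\rfloor.$$

Suppose $k<\tau$. Then $\varepsilon(n-k)\ge K/2\ge K_0$. By (3.6), (5.3) and the identity $\sigma=M(1-Z\sigma)$,
$$\|\sigma(X_k(Z_*),Z_*)\|\le\frac{2C_1}{\varepsilon(n-k)}\le\frac18.$$
The map $(Z_1,Z_2)\mapsto\sigma(X_k(Z_1),Z_2)$ is holomorphic and bounded by 1 when $\|Z_i-Z_*\|<\varepsilon$. By (B), its norm is at most $\frac14$ on $\mathcal O$. Thus, conditionally on the first $k$ steps, Proposition 8 applies at every point of $\mathcal O$.

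Decompose the stopped process $f_{k\wedge\tau}$ into its predictable part and an $L^2(\mathcal O)$-valued martingale. The predictable part has norm at most $C\varepsilon\theta n=CK\theta$. By orthogonality of increments, the martingale has expected squared norm at most $CK\theta$. Hence
$$\mathbb E\|f_\tau\|_2\le CK\theta+\sqrt{CK\theta}\le\tfrac12$$
for small enough $\theta$. By Markov's inequality, $\|f_\tau\|_2\le1$ with probability at least $\frac12$. On that event, $\tau=\lfloor\theta n\rfloor$.

The increments of $f_k$ are bounded by $2\pi d$, so $\|f_\tau\|_2\le1+2\pi d$ surely. By (5.3), $|f_\tau(o)|\le C$ and $\varepsilon\|\partial L_k(o)\|\le C$ for $k=0$ and $k=\tau$. For these two values of $k$, Lemma 10 and (5.2) give
$$|\operatorname{Im}L_k(Z,Z)-\operatorname{Im}L_k(o)|\le7dK+C.$$
Adding the three bounds proves the proposition. ∎

### 5.3 Iteration

Choose $\alpha,p>0$ with $e^{\alpha K_1}=\frac32$ and $(1-\theta/2)^p\le\frac13$. Put $A=e^{\alpha\pi dn_0}$. We claim that, for all $n,X,Z$,
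$$\mathbb E\exp\big(\alpha|\operatorname{Im}(L_n-L_0)(Z,Z)|\big)\le An^p.$$

For $n<n_0$ this follows from the first bound in Lemma 10. For $n\ge n_0$ we use induction on $n$. Conditionally on the process up to time $\tau$, the later increments are those of the process started from $X_\tau(Z)$ in dimension $n-\tau<n$. Since $\lfloor\theta n\rfloor\ge\theta n/2$, the expectation is at most
$$\tfrac32A\,\mathbb E(n-\tau)^p\le\tfrac32An^p\Big(\tfrac12+\tfrac12(1-\theta/2)^p\Big)\le An^p.$$
This proves the claim. Jensen's inequality turns $An^p$ into $2n$ when $\alpha$ is replaced by a smaller constant $c$. By (5.2), this is Theorem 5. ∎

## 6. Proof of Theorem 1

**Linearisation.** We may assume that $P$ has length $m\geq 1$. List the occurrences of letters as $V_1,\dots,V_m$, monomial by monomial, and put $\mathcal V=\mathrm{diag}(V_1,\dots,V_m)$. Then
$$P=A_0+\mathbf b(\mathcal V^*-\mathbf a)^{-1}\mathbf c.$$
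Here $\mathbf a$ is a strictly upper triangular block matrix containing the inner coefficients of the monomials. The block row $\mathbf b$ and the block column $\mathbf c$ contain their first and last coefficients.

For $y\in\mathbb R$, set $\mathbf r=(\mathbf b,\mathbf c^*)/\sqrt2$ and
$$\mathcal K=\begin{pmatrix}0&\mathcal V-\mathbf a^*\\ \mathcal V^*-\mathbf a&0\end{pmatrix},\qquad\mathcal L=\begin{pmatrix}\operatorname{Re}A_0-y&\mathbf r\\ \mathbf r^*&-\mathcal K\end{pmatrix}.$$
The operator $\mathcal K$ is invertible and unitarily equivalent to $-\mathcal K$. Since $P=P^*$, the Schur complement of $-\mathcal K$ in $\mathcal L$ is $P-y$. So $\mathcal L$ is congruent to $(P-y)\oplus(-\mathcal K)$.

For self-adjoint $H$, let
$$\mathrm n(H)=\mathrm{Tr}\,\mathbf 1_{(-\infty,0)}(H)+\tfrac12\mathrm{Tr}\,\mathbf 1_{\{0\}}(H)=\lim_{\eta\downarrow0}\tfrac1\pi\operatorname{Im}\mathrm{Tr}\log(H+2i\eta).$$
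This quantity is invariant under congruence, by Sylvester's law of inertia, which holds in every finite von Neumann algebra. Therefore, in both the matrix model and the free model,
$$\mathrm n(\mathcal L)=\mathrm n(P-y)+mN.\tag{6.1}$$

Realise $U_j$ as $W_{2j-1}W_{2j}^*$ and $u_j$ as $w_{2j-1}w_{2j}^*$. Put $d=2m+1$. Each block row of $\mathcal L$ contains at most one letter. So, for a suitable colouring,
$$\mathcal L(U)=A+WBW^*,\qquad\mathcal L(u)=A+wBw^*,$$
where $A\in M_d(M_N)$ and $B\in M_d$ are deterministic and Hermitian.

**Cayley transform.** Put $A_\eta=A+i\eta$ and $B_\eta=B+i\eta$. The matrices
$$X=(A_\eta-i)(A_\eta+i)^{-1},\qquad Z=(B_\eta-i)(B_\eta+i)^{-1}$$
are strict contractions. For $v=W$ or $v=w$,
$$1-Zv^*Xv=2i\,(B_\eta+i)^{-1}(v^*A_\eta v+B_\eta)(v^*A_\eta v+i)^{-1}.$$
Apply (A) along the segment from $(A_\eta,B_\eta)$ to $(i,i)$. It shows that
$$\mathrm{Tr}\log(1-Zv^*Xv)-\mathrm{Tr}\log(A+vBv^*+2i\eta)$$
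does not depend on $v$. Theorem 5, Fatou's lemma as $\eta\downarrow0$, and (6.1) now give
$$\mathbb E\exp\big(c\,|\mathrm n(P(U)-y)-\mathrm n(P(u)-y)|\big)\le2N,\qquad c=c(m).$$

**Uniformity in $y$.** Let $F_N$ and $F$ be the distribution functions of $\mu_{P(U)}$ and $\mu_{P(u)}$. Take one-sided limits in $y$ and use Fatou's lemma again:
$$\mathbb E\exp\big(cN|F_N(y\pm)-F(y\pm)|\big)\le2N.$$
By monotonicity,
$$d_K\le\frac1N+\max_{1\le j\le N,\ \pm}|F_N(\gamma_j\pm)-F(\gamma_j\pm)|.$$
Hence $\mathbb E\,e^{cNd_K}\le4e^cN^2$. Markov's inequality gives the upper bound in Theorem 1.

**Optimality.** Let $U$ be Haar unitary. Let $\phi$ be the $2\pi$-periodic function of mean zero such that, for $a<b\le a+2\pi$,
$$\phi(b)-\phi(a)=\#\{\text{eigenangles of }U\text{ in }(a,b]\}-N\frac{b-a}{2\pi}.$$
Meckes and Meckes [MM] proved that the expected Kolmogorov distance between the eigenangle distribution and the uniform law has order $N^{-1}\log N$. Thus $\mathbb E\sup|\phi|\ge c\log N$.

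The quantity $|\phi(a)-\phi(2s-a)|$ is the discrepancy of an arc symmetric about $s$. It is therefore at most
$$Nd_K(\mu_{e^{-is}U+e^{is}U^*},\ \mu_{u+u^*}).$$
Since $\phi$ has mean zero, $\sup|\phi|$ is at most the average of this expression over $s\in[0,2\pi]$. Each $e^{-is}U$ is Haar distributed, so taking expectations gives the lower bound. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** Work on the event $d_K\le k/N$. The first bound follows by integration by parts, since $\int|y-z|^{-2}dy=\pi/\operatorname{Im}z$. The second follows from $F(\lambda_j)\ge(j-k)/N$ and $F_N(\gamma_{j+k})\ge j/N$. ∎

**Proof of Corollary 3.** Realise $H_j$ as $U_jD_jU_j^*$, with $D_j$ diagonal and independent of the Haar matrices. Apply Theorem 1 conditionally on the $D_j$. It remains to show that
$$d_K(\mu_{P(uDu^*)},\mu_{P(h)})\le2m\delta,\qquad\delta=\max_jd_K(\mu_{D_j},\nu_j).$$

Suppose two spectra of the same size have counting functions $n_1,n_2$ with $|n_1-n_2|\le l$, where $l$ is an integer. The functions $\min(n_1,n_2+i)$, for $i=l,\dots,0$, form a chain of interlacing spectra from $n_1$ to $\min(n_1,n_2)$. There is a similar chain from $n_2$. Any two interlacing spectra are related by a rank-one perturbation [HJ, §4.3]. So the two spectra are realised by Hermitian matrices whose difference has rank at most $2l$.

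Apply this to $D_j\otimes1_k$ and the $Nk$ quantiles of $\nu_j$, with $l\le Nk\delta+2$. Conjugate the $j$-th pair of matrices by one Haar unitary of size $Nk$, independently for different $j$. Replace each coefficient $A$ of $P$ by $A\otimes1_k$. The two evaluations of $P$ differ by a matrix of rank at most $2ml$. Their spectral measures are therefore within $2ml/(Nk)$ in $d_K$.

As $k\to\infty$, these measures converge weakly to the two free laws, by Voiculescu's theorem [V]. Since $d_K$ is lower semicontinuous under weak convergence, the claim follows. ∎

**Proof of Corollary 4.** For $z\in\mathbb C$, let $F_N$ and $F$ be the singular value distribution functions of $A+U\Sigma V-z$ and of its free version. Both the eigenvalue measure and the Brown measure are $\frac1{2\pi}\Delta$ of the corresponding logarithmic determinant. It therefore suffices to prove, uniformly in $z$, that
$$\mathbb E\int_0^\infty N|F_N(s)-F(s)|\,\frac{ds}s\le C_p(\log N)^2.\tag{7.1}$$

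Theorem 1, applied to $(A+U\Sigma V-z)^*(A+U\Sigma V-z)$, gives $\mathbb E\sup N|F_N-F|\le C\log N$. If $|z|>4N^p$, both laws are supported in $[|z|/2,3|z|/2]$, and (7.1) follows. Otherwise both are supported in $[0,6N^p]$. For fixed $L$, the range $s\ge N^{-L}$ then contributes $O_{p,L}(\log^2N)$.

For small $s$, write
$$A+U\Sigma V-z=(U+B)\Sigma V,\qquad B=(A-z)V^*\Sigma^{-1}.$$
Rudelson and Vershynin [RV, Theorem 1.1] proved that $\mathbb P(s_{\min}(U+B)\le t)\le t^cN^C$ for every fixed matrix $B$, with absolute constants. Conditioning on $V$ gives $\mathbb EF_N(s)\le(sN^p)^cN^C$.

In the free model, $u_1$ is free from the corresponding element $b$. By [HL, Proposition 3.5], the symmetrised law of $|u_1+b|$ is the free additive convolution of $\frac12(\delta_{-1}+\delta_1)$ with the symmetrised law of $|b|$. By subordination and symmetry, its Stieltjes transform at $i\eta$ equals $iy/(1+y^2)$ for some $y>0$. The imaginary part is at most $\frac12$, so the interval $[-\eta,\eta]$ has mass at most $\eta$. Hence $F(s)\le sN^p$.

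For $L$ large in terms of $p$, these two estimates show that the range $s\le N^{-L}$ contributes $O(1)$ to (7.1). ∎
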